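\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gh}{\mathfrak g}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\con}{\operatorname{con}}

\title[Thermalization and metastability for Ising models]{Thermalization from the ground state and metastability for Ising models on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Glauber dynamics of a ferromagnetic Ising model on an arbitrary graph with $n$ vertices. At low temperature and in a small positive field, its mixing time can be exponential in $n$. We prove that, when started from the all-plus configuration, it nevertheless reaches equilibrium in polynomial time, on every graph of bounded degree, at every temperature and for every positive field. For maximal degree $\Delta$, inverse temperature $\beta$ and field $h$, the exponent is $O(1+\beta\Delta/h)$, and the order $\beta\Delta/h$ cannot be improved. Without a bound on the degrees, the optimal bound is $\exp(\Theta(\log^2n))$. We deduce that the hitting times of rare decreasing events, divided by their means, are close to exponential variables. We then turn to zero field and show, under a static condition on the random-cluster model, that 1) the dynamics thermalizes in the plus phase in polynomial time and 2) its exit time from this phase is asymptotically exponential. The condition holds on regular expanders of large girth in the whole low-temperature regime.
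\end{abstract}

\maketitle

{\it MSC 2020}: 60K35, 82C20, 60J27.

\section{Introduction}

This paper is concerned with the Glauber dynamics of a ferromagnetic Ising model on a finite graph with $n$ vertices. Each vertex carries a spin $\pm1$, which is resampled at rate one from its conditional Gibbs law. On graphs of degree at most $\Delta$, Mossel and Sly \cite{MS} proved that the dynamics mixes in time $O(\log n)$ when $(\Delta-1)\tanh\beta<1$. At lower temperatures it may need a time exponential in $n$. A small positive field does not remove the obstruction, since on an expander the minus phase remains a trap. However, this trap has a tiny Gibbs weight, and one expects that the dynamics started from the all-plus configuration never has to deal with it. Gheissari and Sinclair \cite{GS} record as folklore the belief that starting from the ground states cures slow mixing at low temperature. It has been confirmed for several specific geometries but, to our knowledge, no subexponential bound was available on general graphs of bounded degree. Our main result settles the question in a positive field: on every such graph and at every temperature, the dynamics started from all plus mixes in polynomial time.

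The equilibrium measure itself has long been known to be tractable. Jerrum and Sinclair \cite{JS} approximate its partition function on any graph by means of a chain on subgraphs. Guo and Jerrum \cite{GJ} proved that the random-cluster and Swendsen--Wang dynamics mix in polynomial time, and external fields are treated in \cite{FGW,CZ}. These chains either live on another state space or flip whole clusters at once. For the single-spin dynamics, mixing within a phase was first obtained on the complete graph \cite{LLP}. The paper \cite{GS} covers tori, as well as random regular graphs at very low temperature. It reduces the problem to balls of logarithmic radius with plus boundary condition, for which polynomial mixing in the plane has just been proved by Ganguly and Gheissari \cite{GG}. On a general graph such a ball may be the whole graph. Further results for random regular graphs and other structured interactions are in \cite{GSS,LS,PS}. The closest work is that of Galanis and \v Stefankovi\v c \cite{GaSt}, whose approach through equilibrium disagreements gives mixing within a phase in $n^{3/2+o(1)}$ steps on random regular graphs, throughout the low-temperature regime.

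Our strategy for exit times is taken from the study of metastability for interacting neurons by L\"ocherbach and Monmarch\'e \cite{LM}. Like us, they bound their system pathwise by an auxiliary Markov process, driven by the same Poisson noise, whose law can be followed. They then extend a coupling argument of Brassesco, Olivieri and Vares \cite{BOV} to show that exit times are almost memoryless. This last step rests on three properties, which take the following form here.

$-$ {\it Slow escape} holds because the process started from all plus stays above a stationary one.

$-$ {\it Fast thermalization} is the main difficulty. Our auxiliary process is the same spin system in a field which is lowered slowly from a very large value. It stays above the true process, and we show that it remains close to equilibrium all along.

$-$ {\it Fast recurrence}, uniformly in the initial condition, cannot be expected, since a general graph may have many deep traps. We replace it by a bound coming from stationarity.

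Several other ingredients are borrowed. Lemma~\ref{lem:GJ} is the canonical path argument of \cite{JS,GJ}, based on the coupling of Grimmett and Janson \cite{GrJ}; we reprove it in the form that we need. Comparisons between cluster dynamics and local dynamics were developed by Ullrich \cite{U}. Weak Poincar\'e inequalities \cite{RW} have been combined with warm starts and annealing in \cite{EEGP,HMRW}. Comparing a monotone chain started from its top state with a slower chain is the principle behind censoring \cite{PW}, see also \cite{FY}. We claim none of these ideas. The new points are that the Ising model satisfies a weak Poincar\'e inequality with polynomial constants on every graph (Proposition~\ref{prop:wpi}), uniformly along an annealing path, and the consequences of this for the plain dynamics.

The paper is organized as follows. Section~\ref{sec:model} presents the model and states the results. In Section~\ref{sec:wpi} we prove the weak Poincar\'e inequality. The variance is first bounded by flips of random clusters. Light clusters are then flipped one spin at a time, while heavy ones are rare because of the field. Section~\ref{sec:therm} introduces the auxiliary process, proves the main result, Theorem~\ref{thm:main}, and shows that the order of our exponents is optimal. Section~\ref{sec:general} gives a criterion for the exponentiality of exit times. It is applied in Section~\ref{sec:exit}, first in a positive field and then in zero field.

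\subsection*{General notation}
\begin{itemize}
\item $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$ is the total variation distance, and $\osc f=\max f-\min f$.
\item Configurations $\sigma\in\{-1,1\}^V$ are ordered coordinatewise, and $M(\sigma)=\sum_v\sigma_v$. We write $\sigma^C$ for $\sigma$ with the spins of $C\subset V$ reversed. A function is {\it even} if $f(-\sigma)=f(\sigma)$.
\item For weights $(a_v)_{v\in V}$ and $C\subset V$, we put $a(C)=\sum_{v\in C}a_v$.
\item A sequence is {\it negligible} if it is $o(n^{-a})$ for every $a>0$.
\end{itemize}

\section{The model and main results}\label{sec:model}

Let $V$ be a set of $n\ge2$ vertices. We are given couplings $J_{uv}=J_{vu}\ge0$, with $J_{vv}=0$, and fields $h_v\ge0$. The Gibbs measure is
\[
\pi(\sigma)\ \propto\ \exp\Big(\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v\Big).
\]
The Ising model on a graph at inverse temperature $\beta$ corresponds to $J_{uv}=\beta$ on the edges and $J_{uv}=0$ elsewhere. We write $\kappa_v=\sum_uJ_{uv}$ for the total coupling at $v$.

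Each vertex has a Poisson clock of rate one, whose rings carry independent uniform marks in $[0,1]$. When the clock of $v$ rings with mark $U$, the spin $\sigma_v$ becomes $+1$ if
\[
U\le\tfrac12\Big(1+\tanh\big(h_v+\textstyle\sum_uJ_{uv}\sigma_u\big)\Big),
\]
and $-1$ otherwise. The semigroup $(P_t)$ of this dynamics is reversible with respect to $\pi$. A time $t$ corresponds to about $nt$ steps of the discrete-time chain.

All our processes use the same clocks and marks, which are independent of the initial conditions. This {\it synchronous coupling} preserves the order between two configurations, also when the upper one evolves in larger fields. Let $X$ start from all plus, and let $Z$ start from $\pi$. We study
\[
d(t)=\P(X_t\ne Z_t),\qquad T(\varepsilon)=\inf\{t\ge0:\ \|\P(X_t\in\cdot)-\pi\|\le\varepsilon\}.
\]
The distance in the definition of $T(\varepsilon)$ is non-increasing in $t$ and at most $d(t)$. Since each update preserves $\pi$, we have for every set $A$
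\begin{equation}\label{eq:visit}
\P(Z\text{ visits }A\text{ during }[0,t])\le(1+nt)\,\pi(A).
\end{equation}

\begin{ass}\label{ass:field}
There exists $\theta>0$ such that $h_v\ge\theta\kappa_v$ for all $v\in V$.
\end{ass}

\begin{theo}\label{thm:main}
Under Assumption~\ref{ass:field}, for all $t>0$ and $\varepsilon\in(0,1)$,
\[
d(t)\le9n^9\,t^{-\theta/(4+2\theta)}\qquad\text{and}\qquad T(\varepsilon)\le\big(9n^9/\varepsilon\big)^{2+4/\theta}.
\]
\end{theo}

Nothing is assumed about the geometry or the temperature. Taking $\theta=h_*/(\beta\Delta)$ gives the following.

\begin{cor}\label{cor:main}
On every graph of maximal degree $\Delta$, for all $\beta>0$ and all fields $h_v\ge h_*>0$, we have $T(\varepsilon)\le(9n^9/\varepsilon)^{2+4\beta\Delta/h_*}$.
\end{cor}

\begin{rem}
Theorem~\ref{thm:main} also covers graphs of unbounded degree. Consider the two-spin system giving weights $w_+$, $w_-$ and $1$ to the edges $++$, $--$ and $+-$, and a weight $\lambda\le1$ to each minus spin, where $w_+>w_-$ and $w_+w_->1$. On any graph, it is an Ising model satisfying Assumption~\ref{ass:field} with $\theta=\log(w_+/w_-)/\log(w_+w_-)$.
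\end{rem}

If the field stays bounded while the degrees grow, we obtain a quasi-polynomial bound.

\begin{theo}\label{thm:quasi}
Suppose that $J_{uv}\le\beta$ and $h_v\ge h_*>0$ for all $u,v$. There exists $K$, depending only on $\beta$ and $h_*$, such that $T(\varepsilon)\le\exp(K\log^2(n/\varepsilon))$ for all $\varepsilon\in(0,1)$.
\end{theo}

Theorems~\ref{thm:main} and~\ref{thm:quasi} are proven in Section~\ref{sec:upper}. We have not tried to optimize the numerical constants, but the form of both bounds is the right one.

\begin{prop}\label{prop:lower}
Consider the Ising model at inverse temperature $\beta>0$ in a uniform field $h_*>0$.
\begin{enumerate}
\item There is an absolute constant $c>0$ such that, if $\Delta\ge3$ and $c\beta\Delta\ge\max(1,h_*)$, then for all large $n$ some graph with $n$ vertices and maximal degree $\Delta$ satisfies $T(1/2)\ge n^{c\beta\Delta/h_*}$.
\item For all large $n$, some graph with $n$ vertices satisfies $T(1/2)\ge\exp\big(\beta\log^2n/(33h_*^2)\big)$.
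\end{enumerate}
\end{prop}

This is proven in Section~\ref{sec:lower}. We now come to exit times. Let $\tau_A=\inf\{t\ge0:X_t\in A\}$.

\begin{theo}\label{thm:exit}
Under Assumption~\ref{ass:field}, let $A$ be a decreasing event with $0<\pi(A)<1$, and put $\varepsilon=\min\big(1,10n^9\pi(A)^{\theta/(4+3\theta)}\big)$. Then
\[
\sup_{t\ge0}\big|\P(\tau_A>t\,\E\tau_A)-e^{-t}\big|\le6\varepsilon\log(e/\varepsilon).
\]
\end{theo}

For a non-empty event of the form $A=\{M\le\pi(M)-\gamma n\}$, in the setting of Corollary~\ref{cor:main}, the error is exponentially small in $n$ (see Remark~\ref{rem:GHS}). The proof of Theorem~\ref{thm:exit} is in Section~\ref{sec:positive}.

In zero field some hypothesis is needed, as the example of two disjoint expanders shows. Ours is purely static. Put $p_e=1-e^{-2J_e}$ for each pair $e\subset V$. The random-cluster measure $\phi_0$ gives to a set $\omega$ of pairs a probability proportional to
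\[
2^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),
\]
where $k(\omega)$ is the number of connected components, or clusters. Ties for the largest cluster are broken by a fixed rule. We consider a sequence of models with $n\to\infty$.

\begin{ass}\label{ass:zero}
We have $h=0$, and there exists $\delta>0$ with the following property. For every $a>0$ there is $b>0$ such that, for large $n$ and with $\phi_0$-probability at least $1-n^{-a}$, the largest cluster has at least $\delta n$ vertices and every other cluster $C$ satisfies $|C|+\kappa(C)\le b\log n$.
\end{ass}

\begin{theo}\label{thm:zero}
Under Assumption~\ref{ass:zero}, let $\pi^+=\pi(\cdot\mid M>0)$ and $\tau=\tau_{\{M\le0\}}$. For every $a>0$ there exists $c>0$ such that the following holds for large $n$.
\begin{enumerate}
\item We have $\|\P(X_{n^c}\in\cdot)-\pi^+\|\le n^{-a}$. Started from all plus or all minus with equal probabilities, the dynamics is within distance $n^{-a}$ of $\pi$ at all times $t\ge n^c$.
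\item We have $\E\tau\ge n^a$ and $\sup_{t\ge0}|\P(\tau>t\,\E\tau)-e^{-t}|\le n^{-a}$.
\end{enumerate}
\end{theo}

A graph is an {\it $\iota$-expander} if at least $\iota|S|$ edges leave each set $S$ with $|S|\le n/2$.

\begin{prop}\label{prop:expanders}
Fix $\Delta\ge3$ and $\iota>0$. Assumption~\ref{ass:zero} holds for the zero-field Ising model on a sequence of $\iota$-expanders of maximal degree $\Delta$ in each of the following cases.
\begin{enumerate}
\item $\beta$ is larger than a constant depending only on $\Delta$ and $\iota$.
\item The graphs are $\Delta$-regular, $(\Delta-1)\tanh\beta>1$, and every set $S$ of at most $\log^Kn$ vertices spans at most $(1+\epsilon)|S|$ edges. Here $K,\epsilon>0$ are suitable constants depending only on $\Delta,\iota,\beta$.
\end{enumerate}
\end{prop}

Theorem~\ref{thm:zero} and Proposition~\ref{prop:expanders} are proven in Sections~\ref{sec:zero} and~\ref{sec:expanders}.

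\begin{rem}
By the Moore bound \cite{AHL}, the sparsity condition in (2) holds as soon as the girth is much larger than $\log\log n$. It also holds with high probability for random regular graphs. For the latter, the thermalization time in Theorem~\ref{thm:zero} is weaker than the one in \cite{GaSt}.
\end{rem}

\section{A weak Poincar\'e inequality}\label{sec:wpi}

The Dirichlet form of the dynamics is
\[
\cE(f)=\frac12\sum_{v,\sigma}\frac{\pi(\sigma)\pi(\sigma^v)}{\pi(\sigma)+\pi(\sigma^v)}\big(f(\sigma^v)-f(\sigma)\big)^2,
\]
so that
\begin{equation}\label{eq:dir}
\sum_{v,\sigma}\min\big(\pi(\sigma),\pi(\sigma^v)\big)\big(f(\sigma^v)-f(\sigma)\big)^2\le4\cE(f).
\end{equation}
In this section we bound the variance by $\cE(f)$, up to a small multiple of $(\osc f)^2$.

\subsection{The random-cluster representation}

Add a vertex $\gh$, with $\sigma_\gh=+1$ and $J_{v\gh}=h_v$. Let $E$ be the set of pairs of $V\cup\{\gh\}$ with $J_e>0$, and $m=|E|\le n^2$. Put $p_e=1-e^{-2J_e}$. Let $w_e(\sigma)$ be $1$ if the two spins of $e$ agree, and $1-p_e$ otherwise. For $U\subset V$ define
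\[
w_U(\sigma)=\prod_{e\subset U\cup\{\gh\}}w_e(\sigma),\qquad\cZ_h(U)=\sum_{\sigma\in\{-1,1\}^U}w_U(\sigma).
\]
Then $\pi=w_V/\cZ_h(V)$. The Edwards--Sokal coupling (see \cite{G}) gives to a pair $(\omega,\sigma)$, with $\omega\subset E$, the probability
\[
\frac1{\cZ_h(V)}\prod_{e\in\omega}p_e\mathbf1_{\{\sigma\text{ agrees on }e\}}\prod_{e\notin\omega}(1-p_e).
\]
Under it, $\sigma$ has law $\pi$, and $\omega$ has the random-cluster law $\phi_h$ on $V\cup\{\gh\}$. We call a cluster of $\omega$ {\it free} if it does not contain $\gh$. Given $\omega$, the cluster of $\gh$ is plus and the free clusters have independent uniform signs. When $h=0$ the vertex $\gh$ is isolated, and we recover $\phi_0$.

For non-empty $C\subset V$, let $J(C)$ be the sum of the couplings inside $C$, and $J(\partial C)$ the sum of those between $C$ and $V\setminus C$. Let $\con(C)$ be the probability that independent percolation with parameters $p_e$, on the pairs inside $C$, connects $C$. Summing over $\omega$, we find for $\sigma$ constant on $C$
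\begin{equation}\label{eq:cluster}
\P(C\text{ is a free cluster},\ \sigma)=\con(C)\,e^{-2J(\partial C)-2h(C)}\,\frac{w_{V\setminus C}(\sigma)}{\cZ_h(V)}.
\end{equation}
The left-hand side vanishes for all other $\sigma$.

\begin{lem}\label{lem:tail}
We have $\phi_h(C\text{ is a free cluster})\le e^{-h(C)}\phi_0(C\text{ is a cluster})$.
\end{lem}

\begin{proof}
Write $\langle\cdot\rangle_U$ for the zero-field Ising measure on $U$. Then $\cZ_h(U)=\cZ_0(U)e^{-h(U)}R(U)$, where
\[
R(U)=\big\langle e^{\sum_{v\in U}h_v\sigma_v}\big\rangle_U=\sum_{A\subset U}\Big\langle\prod_{v\in A}\sigma_v\Big\rangle_U\prod_{v\in A}\sinh h_v\prod_{v\in U\setminus A}\cosh h_v .
\]
By Griffiths' inequalities \cite[Chapter 3]{FV}, these correlations are non-negative and increase with $U$. Hence $R(V\setminus C)\le R(V)$. Summing \eqref{eq:cluster} over $\sigma$ gives
\[
\phi_h(C\text{ is a free cluster})=e^{-h(C)}\frac{R(V\setminus C)}{R(V)}\,\phi_0(C\text{ is a cluster}).\qedhere
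\]
\end{proof}

For $\eta\subset E$, let $\partial\eta$ be the set of vertices of odd degree in $\eta$. Put $x_e=\tanh J_e$, $x^\eta=\prod_{e\in\eta}x_e$ and $S_A=\sum_{\partial\eta=A}x^\eta$. Let $B\subset E$ contain each $e$ independently with probability $x_e$. For any $A$ and $\omega$,
\[
\sum_{\partial\eta=A}x^\eta\,\P(\eta\cup B=\omega)=\#\{\eta\subset\omega:\partial\eta=A\}\prod_{e\in\omega}x_e\prod_{e\notin\omega}(1-x_e).
\]
The cardinality equals $2^{|\omega|-(n+1)+k(\omega)}$ when $A=\emptyset$. For other $A$ it takes the same value or vanishes. Since $2x_e/(1-x_e)=p_e/(1-p_e)$, we obtain
\begin{equation}\label{eq:sprinkle}
\sum_{\partial\eta=A}x^\eta\,\P(\eta\cup B=\omega)\le S_\emptyset\,\phi_h(\omega),\quad\text{with equality if }A=\emptyset .
\end{equation}
In particular $S_A\le S_\emptyset$. Moreover, if $\eta$ is independent of $B$ and has law $x^\eta/S_\emptyset$ on $\{\partial\eta=\emptyset\}$, then $\eta\cup B$ has law $\phi_h$. This is the coupling of \cite{GrJ}.

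\begin{lem}[after \cite{JS,GJ}]\label{lem:GJ}
For a function $F$ of $\omega$, let $\Gamma(\omega)=\sum_{e\in E\setminus\omega}(F(\omega\cup\{e\})-F(\omega))^2$. Then $\Var_{\phi_h}F\le4m^2(n+1)^2\,\phi_h(\Gamma)$.
\end{lem}

\begin{proof}
Let $(\eta,B)$ and $(\eta',B')$ be two independent copies of the pair above. The symmetric difference $D=\eta\triangle\eta'$ is an edge-disjoint union of cycles. For each such set $D$, fix an ordering of its edges which runs along these cycles one after the other. For $0\le i\le m$, let $D_i$ consist of the first $\min(i,|D|)$ edges, so that $|\partial D_i|\in\{0,2\}$. Put $\eta_i=\eta\triangle D_i$ and $\eta_i'=\eta'\triangle D_i$.

For fixed $i$, the map $(\eta,\eta')\mapsto(\eta_i,\eta_i')$ is injective, because $\eta_i\triangle\eta_i'=D$. It preserves $x^\eta x^{\eta'}$, and $\partial\eta_i=\partial\eta_i'=\partial D_i$. Therefore
\[
\P(\eta_i=\xi)\le\frac{x^\xi S_{\partial\xi}}{S_\emptyset^2}\mathbf1_{\{|\partial\xi|\le2\}}\le\frac{x^\xi}{S_\emptyset}\mathbf1_{\{|\partial\xi|\le2\}} .
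\]
By \eqref{eq:sprinkle}, the law of $\omega_i=\eta_i\cup B$ is at most $(n+1)^2\phi_h$.

Starting from $\omega_m=\eta'\cup B$, replace $B$ by $B'$ one edge at a time, in a fixed order of $E$. This defines $\omega_{m+1},\dots,\omega_{2m}$, all of law $\phi_h$. The sets $\omega_0$ and $\omega_{2m}$ are independent with law $\phi_h$, and consecutive sets differ by at most one edge. Thus
\[
\Var_{\phi_h}F=\tfrac12\E\big(F(\omega_{2m})-F(\omega_0)\big)^2\le m\sum_{i<2m}\E\big[\Gamma(\omega_i)+\Gamma(\omega_{i+1})\big],
\]
and the claim follows.
\end{proof}

\subsection{Flipping clusters}

We treat two situations together. In the {\it general case}, $f$ is arbitrary and $\cC(\omega)$ is the set of free clusters. In the {\it even case}, $h=0$, the function $f$ is even, and $\cC(\omega)$ is the set of clusters in $V$ other than the largest one.

\begin{lem}\label{lem:flip}
In both cases, $\Var_\pi f\le3n^8\,\E\sum_{C\in\cC(\omega)}(f(\sigma^C)-f(\sigma))^2$.
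\end{lem}

\begin{proof}
Put $F(\omega)=\E[f(\sigma)\mid\omega]$ and
\[
Q(\omega)=\sum_{C\in\cC(\omega)}\E\big[(f(\sigma^C)-f(\sigma))^2\mid\omega\big].
\]
The Efron--Stein inequality for the signs of the clusters gives $\Var(f\mid\omega)\le Q(\omega)/4$. In the even case we apply it after fixing the sign of the largest cluster, which affects neither side.

Let $e=\{u,v\}\in E\setminus\omega$. If $u$ and $v$ lie in the same cluster, then $F(\omega\cup\{e\})=F(\omega)$. Otherwise one of their two clusters, say $C$, belongs to $\cC(\omega)$. The law of $\sigma$ given $\omega\cup\{e\}$ is its law given $\omega$, conditioned on $\{\sigma_u=\sigma_v\}$. The map $\sigma\mapsto\sigma^C$ preserves the law given $\omega$ and exchanges this event with its complement. Hence
\[
F(\omega\cup\{e\})-F(\omega)=\tfrac12\,\E\big[f(\sigma)-f(\sigma^C)\mid\omega,\ \sigma_u=\sigma_v\big].
\]
By Jensen's inequality and the same symmetry, the square of this quantity is at most $Q(\omega)/4$. So $\Gamma\le mQ/4$, and Lemma~\ref{lem:GJ} yields
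\[
\Var_\pi f=\E\Var(f\mid\omega)+\Var_{\phi_h}F\le\big(\tfrac14+m^3(n+1)^2\big)\phi_h(Q)\le3n^8\phi_h(Q).\qedhere
\]
\end{proof}

\subsection{From clusters to single spins}

Let $\cS$ be a family of non-empty subsets of $V$. These are the clusters that we are prepared to flip spin by spin. Define
\[
\Lambda(\cS)=\sum_{C\in\cS}\con(C)\,e^{2J(C)},\qquad\rho_h(\cS)=\sum_{C\notin\cS}e^{-h(C)}\phi_0(C\text{ is a cluster}).
\]
The cost $\Lambda(\cS)$ does not depend on the field, and $\rho_h(\cS)$ is non-increasing in the field. Let also $\rho'(\cS)$ be the expected number, under $\phi_0$, of clusters other than the largest which are not in $\cS$.

\begin{prop}\label{prop:wpi}
Put $\rho=\rho_h(\cS)$ in the general case and $\rho=\rho'(\cS)$ in the even case. Then
\[
\Var_\pi f\le12n^9\Lambda(\cS)\,\cE(f)+3n^8\rho\,(\osc f)^2 .
\]
\end{prop}

\begin{proof}
We split the sum in Lemma~\ref{lem:flip}. The clusters outside $\cS$ contribute at most $\rho(\osc f)^2$, by Lemma~\ref{lem:tail} in the general case and by definition in the even case.

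Fix $C=\{v_1,\dots,v_k\}\in\cS$, and write $C_j=\{v_1,\dots,v_j\}$ for $0\le j\le k$. Bounding $w_e$ below by $e^{-2J_e}$ on every pair which meets $C$, we get, for all $\sigma$ and $j$,
\[
w_V(\sigma^{C_j})\ge e^{-2J(C)-2J(\partial C)-2h(C)}\,w_{V\setminus C}(\sigma).
\]
Comparing with \eqref{eq:cluster},
\[
\P(C\text{ is a free cluster},\ \sigma)\le\con(C)\,e^{2J(C)}\min_{0\le j\le k}\pi(\sigma^{C_j}).
\]
Moreover
\[
\big(f(\sigma^C)-f(\sigma)\big)^2\le k\sum_{j=1}^k\big(f(\sigma^{C_j})-f(\sigma^{C_{j-1}})\big)^2 .
\]
Multiply the last two inequalities and sum over $\sigma$, taking $\sigma^{C_{j-1}}$ as the new variable in the $j$-th term. As the $v_j$ are distinct, \eqref{eq:dir} shows that $C$ contributes at most $4n\con(C)e^{2J(C)}\cE(f)$. It remains to sum over $C\in\cS$.
\end{proof}

Our main choice of family is $\cS_W=\{C:\kappa(C)\le W\}$.

\begin{lem}\label{lem:cost}
For all $W\ge0$, we have $\Lambda(\cS_W)\le ne^{2W}$.
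\end{lem}

\begin{proof}
Since $J(C)+J(\partial C)\le\kappa(C)$,
\[
\Lambda(\cS_W)\le e^{2W}\sum_C\con(C)\,e^{-2J(\partial C)}.
\]
The last sum is the expected number of clusters of independent percolation on $V$ with parameters $p_e$. It is at most $n$.
\end{proof}

\section{Thermalization in a positive field}\label{sec:therm}

\subsection{An auxiliary Markov process}

Proposition~\ref{prop:wpi} controls the dynamics only when the initial law has a bounded density.

\begin{lem}\label{lem:warm}
Let $\nu$ be a probability measure with density $\psi\le K$ with respect to $\pi$. Then for all $s>0$,
\[
\|\nu P_s-\pi\|\le2Kn^{9/2}\big(\Lambda(\cS)/s+\rho_h(\cS)\big)^{1/2}.
\]
If $h=0$ and $\psi$ is even, $\rho_h(\cS)$ may be replaced by $\rho'(\cS)$.
\end{lem}

\begin{proof}
By reversibility, $\nu P_s$ has density $P_s\psi$, which takes values in $[0,K]$. It is even if $h=0$ and $\psi$ is even. The derivative of $s\mapsto\Var_\pi(P_s\psi)$ is $-2\cE(P_s\psi)$, and $\cE(P_s\psi)$ is non-increasing by the spectral theorem. Hence $\cE(P_s\psi)\le K^2/(2s)$. Proposition~\ref{prop:wpi} gives
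\[
\Var_\pi(P_s\psi)\le6K^2n^9\big(\Lambda(\cS)/s+\rho\big),
\]
and we conclude with $\|\nu P_s-\pi\|\le\frac12\Var_\pi(P_s\psi)^{1/2}$.
\end{proof}

The density of the all-plus configuration is in general exponentially large. The auxiliary process gets around this.

\begin{prop}\label{prop:aux}
For all non-negative couplings and fields, every family $\cS$ and all $t>0$,
\[
d(t)\le6n^{17/2}\big(\Lambda(\cS)/t+\rho_h(\cS)\big)^{1/2}.
\]
\end{prop}

\begin{proof}
{\bf Step 1.} Let $r=\lceil n\log n\rceil+1$, so that $r\le n^2$. For $1\le j\le r$, let $\mu_j$ be the Gibbs measure with fields
\[
h^{(j)}_v=h_v+\frac{r-j}{2n}.
\]
If $N(\sigma)$ denotes the number of minus spins, then $\mu_j(\sigma)\propto\pi(\sigma)e^{-(r-j)N(\sigma)/n}$. In particular $\mu_r=\pi$. Let $\mu_0$ be the Dirac mass at all plus.

We claim that $\mu_{j-1}\le e\mu_j$ for all $j$. For $j\ge2$, the density is $e^{-N/n}/\mu_j(e^{-N/n})\le e$. For $j=1$, note that the all-plus configuration maximizes $\pi$ and that $e^{-(r-1)/n}\le1/n$. So the inverse of its mass under $\mu_1$ is at most $\sum_\sigma n^{-N(\sigma)}=(1+1/n)^n\le e$.

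{\bf Step 2.} Put $s=t/r$. Let $Y$ start from all plus and evolve in the field $h^{(j)}$ during $((j-1)s,js]$. Write $P^{(j)}$ for the corresponding semigroup. Since $h^{(j)}\ge h$, Lemma~\ref{lem:warm} gives
\[
\|\mu_{j-1}P^{(j)}_s-\mu_j\|\le6n^{9/2}\big(\Lambda(\cS)/s+\rho_h(\cS)\big)^{1/2}.
\]
Markov kernels contract the total variation distance, so these errors add up. As $r\le n^2$,
\[
\|\P(Y_t\in\cdot)-\pi\|\le6n^{15/2}\big(\Lambda(\cS)/t+\rho_h(\cS)\big)^{1/2}.
\]

{\bf Step 3.} Under the synchronous coupling, $Z_t\le X_t\le Y_t$. Consequently
\begin{equation}\label{eq:sandwich}
\P(X_t\ne Z_t)\le\sum_v\big[\P(Y_t(v)=1)-\P(Z_t(v)=1)\big]\le n\,\|\P(Y_t\in\cdot)-\P(Z_t\in\cdot)\|.
\end{equation}
Since $Z_t$ has law $\pi$, this ends the proof.
\end{proof}

\subsection{Upper bounds}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $t\ge1$. Define $W$ by $e^{(2+\theta)W}=t$. If $C\notin\cS_W$ then $h(C)\ge\theta W$. There are at most $n$ clusters, so $\rho_h(\cS_W)\le ne^{-\theta W}$. With Lemma~\ref{lem:cost},
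\[
\Lambda(\cS_W)/t+\rho_h(\cS_W)\le2n\,t^{-\theta/(2+\theta)}.
\]
Proposition~\ref{prop:aux} gives the bound on $d(t)$, and the bound on $T(\varepsilon)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Take $\cS=\{C:|C|\le k\}$, with $k=\lceil h_*^{-1}\log(72n^{18}/\varepsilon^2)\rceil$. Then
\[
\rho_h(\cS)\le ne^{-h_*k}\le\frac{\varepsilon^2}{72n^{17}},\qquad\Lambda(\cS)\le n^ke^{\beta k^2}.
\]
By Proposition~\ref{prop:aux}, $d(t)\le\varepsilon$ for $t=72\,\varepsilon^{-2}n^{17+k}e^{\beta k^2}$.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $k$ be the largest even integer not exceeding $(\log n)/(4h_*)$. Let $H$ be a graph on $k$ vertices in which every partition into two equal halves cuts at least $\ell$ edges. Our graph consists of $\lfloor n/k\rfloor$ disjoint copies of $H$, completed by isolated vertices. Let $A$ be the event that some copy has non-positive magnetization.

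The Gibbs measure of $H$ satisfies $\pi_H(-\sigma)\ge e^{-2h_*k}\pi_H(\sigma)$. Hence $\pi_H(M\le0)\ge e^{-2h_*k}/2\ge n^{-1/2}/2$, and by independence $\pi(A)\to1$.

A copy started from all plus must visit $\{M=0\}$ in order to reach $\{M\le0\}$. The ratio of $\pi_H(M=0)$ to the mass of the all-plus configuration is at most $2^ke^{-2\beta\ell}$. Apply \eqref{eq:visit} to $H$ and condition the stationary process on starting from all plus. For $t\ge1$, this gives
\[
\P(X_t\in A)\le\frac nk(1+kt)\,2^ke^{-2\beta\ell}\le2nt\,2^ke^{-2\beta\ell}.
\]
It follows that, for large $n$,
\[
T(1/2)\ge\frac{e^{2\beta\ell}\,2^{-k}}{8n},
\]
provided the right-hand side is at least $1$.

For (2), take for $H$ the complete graph, so that $\ell=k^2/4$. For (1), we use that there is an absolute constant $c_0>0$ such that, for each $\Delta\ge3$ and all large even $k$, some $\Delta$-regular graph has $\ell\ge c_0\Delta k$ \cite{B}. Take $c=c_0/9$. Our hypothesis gives $2c_0\beta\Delta-\log2\ge c_0\beta\Delta$ and $1\le c_0\beta\Delta/(9h_*)$. The exponent of $n$ is then at least
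\[
\frac{c_0\beta\Delta}{4h_*}-1-o(1)\ge\frac{5c_0\beta\Delta}{36h_*}-o(1),
\]
which exceeds $c\beta\Delta/h_*$ for large $n$.
\end{proof}

\section{Exponentiality of exit times: a general result}\label{sec:general}

The next statement plays the role of the general criterion in \cite[Section 5]{LM}, and rests on the same approximate functional equation. It requires no recurrence estimate, and uses only monotonicity and the invariance of $\pi$. The integration in Step 2 is a classical device of reliability theory.

\begin{prop}\label{prop:general}
Let $A$ be a decreasing event with $0<\pi(A)<1$, and let $Z'$ start from $\mu=\pi(\cdot\mid A^c)$. Suppose that $s>0$ and $\varepsilon\in(0,1]$ satisfy
\begin{equation}\label{eq:crit}
\P\big(Z'\text{ visits }A\text{ during }[0,s],\text{ or }Z'_s\ne X_s\big)\le\varepsilon .
\end{equation}
Then $\sup_{t\ge0}|\P(\tau_A>t\,\E\tau_A)-e^{-t}|\le6\varepsilon\log(e/\varepsilon)$.
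\end{prop}

\begin{proof}
{\bf Step 1.} Let $F_\sigma(t)$ be the probability that the dynamics started from $\sigma$ avoids $A$ during $[0,t]$. Put $F(t)=\P(\tau_A>t)$ and $G(t)=\sum_\sigma\mu(\sigma)F_\sigma(t)$. Since $A$ is decreasing, $F_\sigma\le F$. By the Markov property, $F(t+u)\le F(t)F(u)$.

Let $b(\sigma)$ be the probability of the event in \eqref{eq:crit} when $Z'_0=\sigma$. Outside this event, $X\ge Z'$ also avoids $A$ up to time $s$, and the two processes coincide afterwards. They therefore hit $A$ at the same time. Thus $F_\sigma\ge F-b(\sigma)$, and $G\ge F-\varepsilon$.

By the invariance of $\pi$, for every $\sigma\in A^c$,
\[
\P(Z'_t=\sigma,\ Z'\text{ avoids }A\text{ during }[0,t])\le\frac{\pi(\sigma)}{\pi(A^c)}=\mu(\sigma).
\]
The Markov property at time $t$ now gives
\[
F(t+u)\ge G(t+u)\ge G(t)F(u)-\mu(b)\ge F(t)F(u)-2\varepsilon .
\]
Altogether,
\begin{equation}\label{eq:functional}
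0\le F(t)F(u)-F(t+u)\le\min(2\varepsilon,F(u)).
\end{equation}

{\bf Step 2.} The mean $\E\tau_A$ is positive and finite. We change the unit of time so that it equals $1$. Then $F(2)\le1/2$, and so $F(u)\le2\cdot2^{-u/2}$. Splitting the integral at $u=2\log_2(1/\varepsilon)$, we find
\[
\int_0^\infty\min(2\varepsilon,F(u))\,du\le\frac4{\log2}\,\varepsilon\log(e/\varepsilon)\le\varepsilon':=6\varepsilon\log(e/\varepsilon).
\]
Let $R(t)=\int_t^\infty F$ and $q=F-R$. Integrating \eqref{eq:functional} in $u$ shows that $0\le q\le\varepsilon'$. Since $R(0)=1$ and $R'=-R-q$ almost everywhere,
\[
F(t)-e^{-t}=q(t)-\int_0^te^{-(t-u)}q(u)\,du .
\]
Both terms on the right lie in $[0,\varepsilon']$, which concludes the proof.
\end{proof}

\section{Exponentiality of exit times for the Ising model}\label{sec:exit}

\subsection{Positive field}\label{sec:positive}

\begin{proof}[Proof of Theorem~\ref{thm:exit}]
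The event in \eqref{eq:crit} always occurs when the initial configuration is in $A$. Its probability therefore increases if $Z'$ is replaced by $Z$. Put $\alpha=\theta/(4+2\theta)$ and $s=\pi(A)^{-1/(1+\alpha)}\ge1$. By \eqref{eq:visit} and Theorem~\ref{thm:main}, this probability is at most
\[
2ns\,\pi(A)+9n^9s^{-\alpha}\le10n^9\pi(A)^{\alpha/(1+\alpha)}.
\]
As $\alpha/(1+\alpha)=\theta/(4+3\theta)$, Proposition~\ref{prop:general} gives the result.
\end{proof}

\begin{rem}\label{rem:GHS}
Suppose that $h_v\ge h_*>0$ for all $v$. By the GHS inequality \cite{GHS}, the mean of $M$ in the fields $h_v-h_*+u$ is a concave function of $u\ge0$, with values in $[0,n]$. Its derivative is the variance of $M$, which is thus at most $2n/h_*$ for $u\ge h_*/2$. Hence $\pi(e^{-\lambda(M-\pi(M))})\le e^{\lambda^2n/h_*}$ for $0\le\lambda\le h_*/2$. For $\gamma\in(0,1]$ we obtain $\pi(M\le\pi(M)-\gamma n)\le e^{-\gamma^2h_*n/4}$.
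\end{rem}

\subsection{Zero field}\label{sec:zero}

Here the auxiliary process first evolves in a field of order $(\log n)/n$, which is enough to select the plus phase, and then in zero field. In this subsection $\pi$ and $P_t$ refer to zero field.

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
{\bf Step 1: slow escape.} On the event of Assumption~\ref{ass:zero}, the clusters other than the largest satisfy $\sum|C|^2\le bn\log n$. By Hoeffding's inequality for their signs,
\[
\pi(|M|\le\delta n/2)\le n^{-a}+2\exp\big(-\delta^2n/(8b\log n)\big).
\]
Since $a$ is arbitrary, the left-hand side is negligible. To go from $\{M>0\}$ to $\{M\le0\}$, the dynamics must visit $\{|M|\le1\}$. By \eqref{eq:visit}, the probability that this happens within a polynomial time is negligible, for any initial law whose density with respect to $\pi$ is polynomially bounded.

This applies to the process $Z'$ started from $\pi^+$. As $X\ge Z'$, we get $\E\tau\ge n^a$ for every $a$ and large $n$. Moreover $\P(Z'_s=\sigma)\le\pi^+(\sigma)$ whenever $M(\sigma)>0$. So $\|\P(Z'_s\in\cdot)-\pi^+\|$ is negligible for polynomial $s$.

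{\bf Step 2: a small field.} Fix $a>0$, and set
\[
a_1=2a+25,\qquad\gamma=2a_1/\delta,\qquad a_2=a_1+2\gamma .
\]
Let $b_1,b_2$ be given by Assumption~\ref{ass:zero} for the exponents $a_1+1$ and $a_2+1$. Put $\cS^i=\cS_{b_i\log n}$, so that $\Lambda(\cS^i)\le n^{1+2b_i}$ by Lemma~\ref{lem:cost}. Let $s=n^c$ with $c=1+a_2+2\max(b_1,b_2)$.

Let $\bar\pi$ be the Gibbs measure in the uniform field $\bar h=\gamma(\log n)/n$. Let $Y$ start from all plus and evolve in the field $\bar h$ up to time $s/2$, and in zero field afterwards. On the event of Assumption~\ref{ass:zero}, only the largest cluster can lie outside $\cS^1$. Hence
\[
\rho_{\bar h}(\cS^1)\le n\cdot n^{-a_1-1}+n^{-\gamma\delta}\le2n^{-a_1}.
\]
By Proposition~\ref{prop:aux}, $\|\P(Y_{s/2}\in\cdot)-\bar\pi\|\le12n^{-a-4}\le n^{-a-2}$ for large $n$.

{\bf Step 3: removing the field.} Put $\nu=\bar\pi P_{s/2}$, and let $\tilde\nu$ be the average of $\nu$ and of its image under $\sigma\mapsto-\sigma$. By Jensen's inequality $\pi(e^{\bar hM})\ge1$, so $\bar\pi$ has a density $\psi\le e^{\bar hM}\le n^\gamma$ with respect to $\pi$. The measure $\tilde\nu$ is the law at time $s/2$ of the dynamics whose initial density is the even part of $\psi$. Since $\rho'(\cS^2)\le n^{-a_2}$, the even case of Lemma~\ref{lem:warm} gives
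\[
\|\tilde\nu-\pi\|\le2n^{\gamma+9/2}(3n^{-a_2})^{1/2}\le n^{-a-2}.
\]

On $\{M\le-\delta n/2\}$ we have $\psi\le n^{-a_1}$. Together with Step 1, this shows that $\nu(M\le0)\le2n^{-a_1}$ for large $n$. For $D\subset\{M>0\}$, using $\pi(M>0)\le1/2$,
\[
\nu(D)\le2\tilde\nu(D)\le2\pi(D)+2n^{-a-2}\le\pi^+(D)+2n^{-a-2}.
\]
Hence $\|\nu-\pi^+\|\le3n^{-a-2}$. With Step 2, $\|\P(Y_s\in\cdot)-\pi^+\|\le4n^{-a-2}$.

{\bf Conclusion.} We have $Z'\le X\le Y$. As in \eqref{eq:sandwich}, Steps 1 and 3 give $\P(X_s\ne Z'_s)\le5n^{-a-1}$. So the law of $X_s$ is within $6n^{-a-1}$ of $\pi^+$. Averaging $\pi^+$ with its image under $\sigma\mapsto-\sigma$ gives $\pi(\cdot\mid M\ne0)$, which is at negligible distance from $\pi$. Since the distance to $\pi$ does not increase with time, (1) follows.

Finally, \eqref{eq:crit} holds for $A=\{M\le0\}$ with $\varepsilon=6n^{-a-1}$. Proposition~\ref{prop:general} completes the proof of (2).
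\end{proof}

\subsection{Expanders}\label{sec:expanders}

It remains to check Assumption~\ref{ass:zero}. By \eqref{eq:sprinkle} we may write $\omega=\eta\cup B$, where $B$ is Bernoulli percolation with parameter $x=\tanh\beta$, independent of $\eta$. We condition on $\eta$, and all bounds will be uniform in $\eta$. As $\kappa(C)\le\beta\Delta|C|$, we only need to control the sizes of the clusters. For (2) we adapt the sprinkling argument of \cite{AKS,ABS}. Hypotheses of the same kind were used for Bernoulli percolation by Diskin and Krivelevich \cite{DK}.

\begin{proof}[Proof of Proposition~\ref{prop:expanders}(1)]
If $|S|\le n/2$, no edge of $\omega$ leaves $S$ with probability at most $q^{|S|}$, where $q=(1-x)^\iota$. Take $\beta$ so large that $q\le\min(e^{-2}/\Delta,2^{-8})$. There are at most $n(e\Delta)^k$ connected sets of size $k$. So the probability that some cluster has size in $[k,n/2]$ is at most $2ne^{-k}$.

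If no cluster has more than $n/2$ vertices, then some union of clusters has size in $[n/4,n/2]$. This has probability at most $2^nq^{n/4}\le2^{-n}$. The assumption follows, with $\delta=1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expanders}(2)]
Fix $x_1<x$ and $\epsilon>0$ such that $x_1(\Delta-1-\epsilon)>1+\epsilon$. Write $B=B_1\cup B_2$, where $B_1,B_2$ are independent percolations with parameters $x_1$ and $x_2>0$. Put $\omega_1=\eta\cup B_1$. Call a random edge set {\it admissible} if its edges are present independently, each with probability at least $x_1$. Let $L=\log^Kn$, where $K\ge4$ is chosen in Step 4.

{\bf Step 1.} Consider an admissible set, a non-empty $U\subset V$ and an integer $k\le L$. We claim that the union of the clusters meeting $U$ has exactly $k$ vertices with probability at most $e^{-c_1k}$, where $c_1=c_1(\Delta,x_1,\epsilon)>0$.

Explore this union from $U$ by revealing its incident edges one at a time. If it has $k$ vertices, then by sparsity at least $(\Delta-1-\epsilon)k$ edges are revealed, and at most $(1+\epsilon)k$ of them are present. The claim follows from Hoeffding's bound for a binomial variable with parameters $\lceil(\Delta-1-\epsilon)k\rceil$ and $x_1$.

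{\bf Step 2.} Call a cluster {\it small} if it has at most $b\log n$ vertices, and {\it large} if it has more than $L$. Pass from $\omega_1$ to $\omega$ by going through the edges of the graph in a fixed order, adding those which belong to $B_2$. This produces at most $\Delta n$ sets, all admissible. By Step 1, for $b$ large in terms of $a$, all their clusters are small or large with probability at least $1-n^{-a-1}$.

One edge cannot merge two small clusters into a large one. So, on this event, each cluster of $\omega$ is small or contains a large cluster of $\omega_1$.

{\bf Step 3.} By expansion, there is $R=O(\log\log n)$, not depending on $K$, such that each ball of radius $R$ contains a set $U$ of $\lceil\log^2n\rceil$ vertices. By Step 1, except with negligible probability, the clusters of $\omega_1$ meeting $U$ cover more than $L$ vertices. One of them is then not small. On the event of Step 2, it follows that every vertex is within distance $R$ of a large cluster of $\omega_1$.

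{\bf Step 4.} Condition on such an $\omega_1$, and assign each vertex to a nearest large cluster. Split the large clusters into two non-empty families, labelled so that at most $n/2$ vertices are assigned to the first one. If this family has $j$ clusters, at least $\iota jL$ edges join the two corresponding sets of vertices. Each of these edges lies on a walk of length at most $2R+1$ from one family to the other. Each such walk meets at most $\Delta^{O(R)}$ of the others, and it is contained in $B_2$ with probability at least $x_2^{2R+1}$.

Select greedily a collection of disjoint walks. The probability that $B_2$ fails to join the two families is then at most $\exp(-jL/\log^{K_0}n)$, where $K_0$ does not depend on $K$. Take $K=\max(4,K_0+2)$. There are at most $n^j$ families of $j$ clusters. By a union bound, except with negligible probability, all large clusters of $\omega_1$ lie in a single cluster of $\omega$. By Step 2, this is the only cluster of $\omega$ which is not small.

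{\bf Step 5.} Let $N$ be the number of vertices whose cluster in $\omega$ is not small. Choose $k_0$ such that $\sum_{k\ge k_0}e^{-c_1k}\le1/2$. Each vertex $v$ belongs to a tree on $k_0$ vertices, which is contained in $\omega$ with probability at least $x^{k_0}$. Given this event $\omega$ is still admissible, so by Step 1 the cluster of $v$ is large with conditional probability at least $1/2$. Hence $\E N\ge2\delta n$, where $\delta=x^{k_0}/4$ does not depend on $a$.

Changing one edge changes $N$ by at most $2b\log n$. By the bounded differences inequality, $N\ge\delta n$ except with negligible probability. Together with Step 4, this proves Assumption~\ref{ass:zero}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, Largest random component of a $k$-cube, Combinatorica 2 (1982).

\bibitem{ABS} N. Alon, I. Benjamini and A. Stacey, Percolation on finite graphs and isoperimetric inequalities, Ann. Probab. 32 (2004).

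\bibitem{AHL} N. Alon, S. Hoory and N. Linial, The Moore bound for irregular graphs, Graphs Combin. 18 (2002).

\bibitem{B} B. Bollob\'as, The isoperimetric number of random regular graphs, European J. Combin. 9 (1988).

\bibitem{BOV} S. Brassesco, E. Olivieri and M. E. Vares, Couplings and asymptotic exponentiality of exit times, J. Stat. Phys. 93 (1998).

\bibitem{CZ} X. Chen and X. Zhang, A near-linear time sampler for the Ising model with external field, SODA 2023.

\bibitem{DK} S. Diskin and M. Krivelevich, Components, large and small, are as they should be II: supercritical percolation on regular graphs of constant degree, preprint (2024).

\bibitem{EEGP} A. El Alaoui, R. Eldan, R. Gheissari and A. Piana, Fast relaxation of the random field Ising dynamics, preprint (2023).

\bibitem{FGW} W. Feng, H. Guo and J. Wang, Swendsen--Wang dynamics for the ferromagnetic Ising model with external fields, Inform. and Comput. 294 (2023).

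\bibitem{FY} W. Feng and M. Yang, Rapid mixing of Glauber dynamics for monotone systems via entropic independence, preprint (2025).

\bibitem{FV} S. Friedli and Y. Velenik, Statistical Mechanics of Lattice Systems, Cambridge University Press, 2017.

\bibitem{GaSt} A. Galanis and D. \v Stefankovi\v c, Low-temperature sampling via equilibrium disagreements, arXiv:2611.08416.

\bibitem{GG} S. Ganguly and R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.

\bibitem{GS} R. Gheissari and A. Sinclair, Low-temperature Ising dynamics with random initializations, arXiv:2106.11296.

\bibitem{GSS} R. Gheissari, A. Sly and Y. Sohn, Rapid phase ordering for Ising and Potts dynamics on random regular graphs, preprint (2025).

\bibitem{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, J. Math. Phys. 11 (1970).

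\bibitem{G} G. Grimmett, The Random-Cluster Model, Springer, 2006.

\bibitem{GrJ} G. Grimmett and S. Janson, Random even graphs, Electron. J. Combin. 16 (2009).

\bibitem{GJ} H. Guo and M. Jerrum, Random cluster dynamics for the Ising model is rapidly mixing, Ann. Appl. Probab. 28 (2018).

\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman and D. X. Wu, Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses, STOC 2025.

\bibitem{JS} M. Jerr um and A. Sinclair, Polynomial-time approximation algorithms for the Ising model, SIAM J. Comput. 22 (1993).

\bibitem{LLP} D. A. Levin, M. J. Luczak and Y. Peres, Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability, Probab. Theory Related Fields 146 (2010).

\bibitem{LS} Z. Li and A. Sly, Improved rapid phase ordering for Ising and Potts dynamics on random regular graphs, arXiv:2610.27673.

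\bibitem{LM} E. L\"ocherbach and P. Monmarch\'e, Metastability for systems of interacting neurons, arXiv:2004.13353.

\bibitem{MS} E. Mossel and A. Sly, Exact thresholds for Ising--Gibbs samplers on general graphs, Ann. Probab. 41 (2013).

\bibitem{PS} V. Paliy and Y. Sohn, Rapid mixing within a phase for Ising models, arXiv:2610.23777.

\bibitem{PW} Y. Peres and P. Winkler, Can extra updates delay mixing?, Comm. Math. Phys. 323 (2013).

\bibitem{RW} M. R\"ockner and F.-Y. Wang, Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups, J. Funct. Anal. 185 (2001).

\bibitem{U} M. Ullrich, Comparison of Swendsen--Wang and heat-bath dynamics, Random Structures Algorithms 42 (2013).

\end{thebibliography}

\end{document}
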